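\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\gw}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Vitali sets and the Banach--Tarski paradox\footnote{2020 AMS subject classification 03E25, 03E35, 43A07.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
I prove in ZF that the existence of a Vitali set implies the Banach--Tarski paradox. A balanced extension of the Solovay model shows that an injection of $\R/\Q$ into $\R$ does not suffice.
\end{abstract}

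\section{Introduction}

\noindent The purpose of balanced forcing \cite{geometric, zapletal} is to decide which consequences of the Axiom of Choice imply which others. The two best known consequences are the Vitali set \cite{vitali} and the Banach--Tarski paradox \cite{bt}, and they look like natural candidates for a separation. The first selects points from the orbits of a countable abelian group. The usual proof of the second selects points from the orbits of a free group of rotations, and it depends on that group not being amenable. The main result of this paper is that the weaker looking choice is enough.

\begin{theorem}
\label{maintheorem}
\textnormal{(ZF)} Suppose that there is a Vitali set, and let $d\geq 3$. Then any two bounded subsets of $\R^d$ with nonempty interior are equidecomposable by orientation preserving isometries.
\end{theorem}

\noindent In particular, the paradox follows from the existence of a discontinuous additive function on $\R$. It also holds in every balanced extension of the Solovay model which contains a Vitali set, including those obtained in \cite{zapletal} by coloring rational distance graphs.

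The closest earlier result that I know of is the theorem of Pawlikowski \cite{pawlikowski}, building on Foreman and Wehrung \cite{fw}, that the Hahn--Banach theorem implies the paradox. That proof places a finitely additive measure on each orbit of the free group. Dougherty and Foreman \cite{df} obtained the paradox without choice, but only up to a nowhere dense set. Whether principles of the Hahn--Banach kind produce Vitali sets is studied in \cite{kz, zbpi}. I know of no earlier derivation of the paradox from a Vitali set.

The proof makes no choice on the orbits of the rotation group. It runs a random walk on a ball, alternating rational rotations with rational translations. The rotations scatter the translations over exponentially many points of a single coset of $\Q^3$, and a Vitali set marks only one of these points. The walk therefore meets the marked points exponentially rarely, and this estimate converts into a paradoxical decomposition by an explicit formula.

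Several ingredients are borrowed. The free pair of rotations and the calculation modulo $5$ are classical \cite{tw}. The interplay of translations with a nonamenable linear group recalls the work of Margulis on invariant measures \cite{margulis}, and the estimate resembles those for lamplighter walks \cite{kv}. Superharmonic functions built from Green series are standard \cite{woess}. Bounded flows as witnesses of nonamenability appear in \cite{bw}, and flows are turned into equidecompositions in \cite{mu}.

Two further theorems describe the surroundings of Theorem~\ref{maintheorem}. A \emph{ladder system} is a function which assigns to each countable limit ordinal an increasing cofinal $\gw$-sequence.

\begin{theorem}
\label{laddertheorem}
\textnormal{(ZF)} Suppose that there is a Vitali set and a ladder system. Then the orbit equivalence relation of every action of a countable group on a subset of $2^\gw$ has a transversal.
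\end{theorem}

\begin{theorem}
\label{consistencytheorem}
Relative to an inaccessible cardinal, it is consistent with ZF+DC that $\R/\Q$ injects into $\R$ and that any two Borel subsets of $\R^d$ which are equidecomposable by isometries have the same Lebesgue measure.
\end{theorem}

\noindent I do not know whether the ladder system can be omitted from Theorem~\ref{laddertheorem}. Nor do I know whether a Vitali set alone yields a paradoxical decomposition of the sphere by rotations.

Section~\ref{basicsection} introduces thin sets for random walks and shows that they produce paradoxes. Section~\ref{euclideansection} extracts a thin set from a Vitali set and proves Theorem~\ref{maintheorem}. Section~\ref{transversalsection} proves Theorem~\ref{laddertheorem}. Section~\ref{randomsection} isolates a class of forcings which do not add the paradox and proves Theorem~\ref{consistencytheorem}.

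The base theory of Sections \ref{basicsection}--\ref{transversalsection} is ZF, unless stated otherwise. A \emph{Vitali set} is a set $Y\subset\R$ meeting every coset of $\Q$ in exactly one point. It is used in only one way. An enumeration of $\Q^d$, shifted by the unique point of $Y^d$ in a given coset of $\Q^d$, well-orders that coset. I call this the \emph{Vitali order} of the coset.

\section{Thin sets: basics}
\label{basicsection}

Throughout this section, $\Gamma$ is a group acting on a set $X$.

\begin{definition}
Let $A, B\subseteq X$ and $k, m\in\gw$.

\begin{enumerate}
\item Write $k\cdot A\preceq m\cdot B$ if there is an injection $h\colon A\times k\to B\times m$ and a finite set $F\subseteq\Gamma$ such that the first coordinate of $h(x, i)$ always belongs to $Fx$;
\item the sets $A, B$ are \emph{equidecomposable} if this holds with $k=m=1$ and with $h$ a bijection.
\end{enumerate}
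\end{definition}

\noindent Sorting the points by the first element of $F$ which works for them recovers the usual definition with finitely many pieces. The relation $\preceq$ is transitive, and $k\cdot A\preceq m\cdot A$ implies $(k+1)\cdot A\preceq (m+1)\cdot A$. If $A\preceq B$ and $B\preceq A$, then $A$ and $B$ are equidecomposable. This observation of Banach needs no choice, since the Schr\"oder--Bernstein bijection agrees at each point with the first injection or with the inverse of the second.

\begin{definition}
Let $B\subseteq X$ be a set.

\begin{enumerate}
\item A \emph{walk} on $B$ is a function $K\colon B\times B\to[0, 1]$ with the following properties: $K(x, y)=K(y, x)$; for some finite set $F\subseteq\Gamma$, $K(x, y)>0$ implies $y\in Fx$; and $\sum_yK(x, y)=1$ for all $x\in B$. For a function $u\colon B\to\R$, write $Ku(x)=\sum_yK(x, y)u(y)$;
\item the \emph{components} of the walk are the connected components of the graph $\{\langle x, y\rangle\colon K(x, y)>0\}$. A set $O\subseteq B$ is \emph{complete} if it meets every component;
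\item a set $O\subseteq B$ is \emph{thin} if there is $\theta\in(0,1)$ such that $K^n1_O(x)\leq\theta^n$ for all $x\in B$ and all $n\in\gw$.
\end{enumerate}
\end{definition}

\noindent Here $K^n1_O(x)$ is the probability that the walk started at $x$ is in $O$ after $n$ steps. All probabilities in this section and the next are finite sums.

\begin{proposition}
\label{thinproposition}
Suppose that some walk on $B$ has a complete thin set. Then there is $m\in\gw$ such that $k\cdot B\preceq m\cdot B$ holds for every $k\in\gw$.
\end{proposition}

\begin{proof}
Let $K, F, O, \theta$ be as in the definitions. Assume that $F$ contains the unit, and fix an enumeration of $F$. Choose a number $\lambda\in(\theta, 1)$ and define
\[u(x)=\sum_{n\in\gw}\lambda^{-n}K^n1_O(x).\]
The series converges since $O$ is thin, and its sum is positive at every point since $O$ is complete. Moreover, $Ku=\lambda(u-1_O)\leq\lambda u$. Now put
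\[f(x, y)=K(x, y)\,\frac{u(x)-u(y)}{u(x)+u(y)}.\]
Clearly $|f|\leq 1$, and $f(x, y)=-f(y, x)$ because $K$ is symmetric. The function $\psi(t)=(1-t)/(1+t)$ is convex and decreasing on the positive reals. By Jensen's inequality, for every $x\in B$,
\[\sum_yf(x, y)=\sum_yK(x, y)\,\psi\Big(\frac{u(y)}{u(x)}\Big)\geq\psi\Big(\frac{Ku(x)}{u(x)}\Big)\geq\psi(\lambda)>0.\]

Let $N\in\gw$ satisfy $N\psi(\lambda)\geq|F|+1$, and let $g(x, y)$ be $Nf(x, y)$ rounded toward zero to an integer. The function $g$ is antisymmetric and bounded by $N$. For a fixed $x$ the rounding changes at most $|F|$ values, each by less than $1$. Therefore
\[\sum_yg(x, y)\geq 1\quad\text{for every }x\in B.\]

Let $m=N|F|$, and think of the pairs $\langle x, i\rangle$ with $i\leq m$ as $m+1$ tokens placed at $x$. Whenever $g(x, y)>0$, move $g(x, y)$ of these tokens from $x$ to $y$. At most $m$ tokens leave $x$, so there are enough of them. Every point sends out more tokens than it receives, so it ends up with at most $m$ tokens.

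No choice is involved here. The enumeration of $F$ orders the finite set $Fx$, and the departing tokens are assigned to their destinations in this order. The tokens which end up at $x$ all come from $Fx$, by the symmetry of $K$. Number them by the position of their origin in $Fx$ and then by their second coordinate. This defines an injection witnessing $(m+1)\cdot B\preceq m\cdot B$. It follows that $(k+1)\cdot B\preceq k\cdot B$ for every $k\geq m$, and transitivity completes the proof.
\end{proof}

\section{Thin sets: Euclidean space}
\label{euclideansection}

In this section, $\Gamma$ is the group of orientation preserving isometries of $\R^3$. Consider the rotations
\[a=\frac15\begin{pmatrix}3&-4&0\\4&3&0\\0&0&5\end{pmatrix},\qquad b=\frac15\begin{pmatrix}5&0&0\\0&3&-4\\0&4&3\end{pmatrix},\]
and let $S=\{-1, 1\}^3\subset\Z^3$. For a word $h$ in the \emph{letters} $a^{\pm1}, b^{\pm1}$, write $|h|$ for its length after reduction. The same symbol $h$ denotes the rotation which the word defines.

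\begin{proposition}
\label{wordproposition}
For every word $h$, $h\Z^3\subseteq 5^{-|h|}\Z^3$. If $|h|\geq 1$ and $s\in S$, then $hs\notin 5^{-(|h|-1)}\Z^3$.
\end{proposition}

\begin{proof}
The first sentence is clear. For the second, note that for $v\in\Z^3$, modulo $5$,
\[5a^{\pm1}v\equiv(v_1\pm2v_2)\cdot(3, \pm4, 0),\qquad 5b^{\pm1}v\equiv(v_2\pm2v_3)\cdot(0, 3, \pm4).\]
Thus for each letter $r$, these formulas give a linear form $\ell_r$ and a vector $w_r\not\equiv 0$ such that $5rv\equiv\ell_r(v)w_r$. If $s\in S$, then $\ell_r(s)\in\{\pm1, \pm3\}$. If $r'\neq r^{-1}$, then $\ell_r(w_{r'})\in\{11, \pm6, \pm4\}$. None of these numbers is divisible by $5$. By induction on the length of a reduced word $h$ with leftmost letter $r$, the integer vector $5^{|h|}hs$ is congruent to a nonzero multiple of $w_r$. In particular, it is not divisible by $5$.
\end{proof}

\begin{example}
\label{walkexample}
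Let $B\subset\R^3$ be the closed ball of radius $4$ about the origin.

\begin{enumerate}
\item The \emph{rotation step} $R$ applies one of the four letters, chosen uniformly at random.
\item The \emph{translation step} $T$ does nothing with probability $1/2$. Otherwise, it chooses $s\in S$ uniformly at random and moves the current point $x$ to $x+s$, provided that $x+s\in B$. If $x+s\notin B$, the point stays in place.
\end{enumerate}

\noindent Then $K=TRT$ is a walk on $B$. At every point of $B$, the displacement of a translation step is zero with probability at most $15/16$, and it is nonzero with probability at most $1/2$.
\end{example}

\begin{proof}
The set of letters is closed under inverses and $S=-S$, so $R$ and $T$ are symmetric. Hence $TRT$ is symmetric as well. It uses only the finitely many isometries $x\mapsto r(x+s)+s'$, where $r$ is a letter and $s, s'\in S\cup\{0\}$.

For the last sentence, it is enough to find for each $x\in B$ a vector $s\in S$ with $x+s\in B$. Let $s_j=-1$ if $x_j\geq0$ and $s_j=1$ otherwise. Then
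\[\|x+s\|^2=\|x\|^2-2\sum_j|x_j|+3\leq\|x\|^2-2\|x\|+3\leq 11,\]
so $x+s\in B$.
\end{proof}

\begin{proposition}
\label{decayproposition}
Let $O\subseteq B$ be a set such that $O\cap C\cap L$ has at most one element for every component $C$ of $K$ and every coset $L$ of $\Q^3$. Then $O$ is thin.
\end{proposition}

\begin{proof}
Fix $x\in B$ and $n\geq 1$, and run the walk from $x$ for $n$ steps. This involves $n$ random letters $r_1, \dots, r_n$, in this order, and $2n$ translation steps. For $0\leq i\leq n$, let \emph{block} $i$ consist of the translation steps performed after exactly $i$ rotations; every block is nonempty. Let $h_i=r_n\cdots r_{i+1}$, so that $h_n$ is the empty word. The endpoint $z$ of the run is the sum of $h_0x$ and of one \emph{contribution} for each translation step. A step in block $i$ with displacement $s\in S\cup\{0\}$ contributes $h_is$.

\begin{claim}
Conditionally on the letters $r_1, \dots, r_n$, the probability that $z\in O$ is at most $(15/16)^{|h_0|}$.
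\end{claim}

\begin{proof}
The letters are independent of the random choices made in the translation steps. So, after conditioning, each translation step still obeys the bounds of Example~\ref{walkexample}, given all the preceding steps.

The point $z$ lies in the component of $x$ and in the coset $h_0x+\Q^3$. Both are now fixed. Hence there is at most one point $o\in O$ which $z$ can equal. If there is none, the claim is trivial.

The numbers $|h_0|, |h_1|, \dots, |h_n|=0$ change by exactly one at a time. For each $m$ with $1\leq m\leq|h_0|$, let $i(m)$ be the largest index $i$ such that $|h_i|=m$. Then $|h_j|\leq m-1$ for all $j>i(m)$. Call the last step of block $i(m)$ the $m$-th \emph{critical step}. There are $|h_0|$ distinct critical steps.

Consider the $m$-th critical step, and let $y$ be the sum of $h_0x$ and the contributions of all earlier steps. By Proposition~\ref{wordproposition}, the contributions of all later steps belong to $5^{-(m-1)}\Z^3$. So the equality $z=o$ requires the displacement $s$ of this step to satisfy
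\begin{equation}
\label{criticalequation}
o-y-h_{i(m)}s\in 5^{-(m-1)}\Z^3.
\end{equation}
If (\ref{criticalequation}) held both for $s=0$ and for some $s\in S$, subtraction would contradict Proposition~\ref{wordproposition}. Thus, once the earlier steps are known, (\ref{criticalequation}) either excludes the zero displacement or excludes all nonzero displacements. In both cases, its conditional probability is at most $15/16$. Multiplying over the critical steps proves the claim.
\end{proof}

\noindent It remains to average over the letters. Write $\beta=15/16$. Multiplying a word on the left by a random letter increases its reduced length by one with probability at least $3/4$, and otherwise decreases it by one. Therefore each new letter multiplies the expected value of $\beta^{|h|}$ by at most
\[\theta=\frac34\beta+\frac14\beta^{-1}=\frac{931}{960}<1.\]
It follows that $K^n1_O(x)\leq\theta^n$, as required.
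\end{proof}

\begin{proof}[Proof of Theorem~\ref{maintheorem}]
For every component $C$ of $K$ and every coset $L$ of $\Q^3$ which meets $C$, take the first point of $C\cap L$ in the Vitali order of $L$. Let $O$ be the set of all these points. It is clearly complete, and it is thin by Proposition~\ref{decayproposition}. Proposition~\ref{thinproposition} provides $m\in\gw$ such that $k\cdot B\preceq m\cdot B$ for all $k\in\gw$.

Now let $d\geq3$ and $D=B\times[0, 1]^{d-3}$. Extending the isometries by the identity on the additional coordinates gives $k\cdot D\preceq m\cdot D$ for all $k$. Conjugating them by a dilation gives the same for $\varepsilon D$, for every $\varepsilon>0$, with the same $m$.

Let $A_0, A_1\subset\R^d$ be bounded sets with nonempty interior. Choose $\varepsilon>0$ so small that $A_1$ contains $m$ pairwise disjoint translates of $\varepsilon D$. Then choose $k$ so large that $k$ translates of $\varepsilon D$ cover $A_0$. Now
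\[A_0\preceq k\cdot\varepsilon D\preceq m\cdot\varepsilon D\preceq A_1.\]
By symmetry $A_1\preceq A_0$, so the two sets are equidecomposable.
\end{proof}

\begin{corollary}
Each of the following implies the Banach--Tarski paradox:

\begin{enumerate}
\item there is a discontinuous additive function from $\R$ to $\R$;
\item for some $d\geq1$, the graph connecting distinct points of $\R^d$ at rational distance has countable chromatic number.
\end{enumerate}
\end{corollary}

\begin{proof}
Larson and Zapletal \cite{discontinuous} proved in ZF that (1) yields a Vitali set. For (2), restrict the coloring to a coordinate axis. It is injective on each coset of $\Q$, so the points of least color in the cosets form a Vitali set.
\end{proof}

\noindent The construction also says something in the presence of choice.

\begin{corollary}
\textnormal{(ZFC)} Let $Y$ be any Vitali set, and let $\mathcal A$ be the $\sigma$-algebra generated by the Borel subsets of $\R^3$ and the isometric copies of $Y^3$. No finitely additive isometry invariant measure on $\mathcal A$ gives the ball $B$ a finite positive value.
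\end{corollary}

\begin{proof}
For $q\in\Q^3$, the set of points $x\in B$ such that $x+q$ is in the component of $x$ is Borel. So the set $O$ in the proof of Theorem~\ref{maintheorem} is a countable Boolean combination of Borel sets and translates of $Y^3$. The algebra $\mathcal A$ is invariant under isometries, so the function $u$ in the proof of Proposition~\ref{thinproposition} is $\mathcal A$-measurable. The pieces witnessing $(m+1)\cdot B\preceq m\cdot B$ therefore belong to $\mathcal A$.
\end{proof}

\section{Transversals}
\label{transversalsection}

Fix an action of a countable group $\{\gamma_k\colon k\in\gw\}$ on a set $X\subseteq2^\gw$, with orbit equivalence relation $E$. A \emph{selector} for an equivalence relation on $X$ is a function which is constant on each class and takes its value in that class. The plan is to enlarge a subrelation of $E$ by transfinite recursion, keeping a selector all along.

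The successor step uses a standard coloring argument, as in \cite{kst}. The limit step is a relative of the theorem that hypersmooth countable Borel equivalence relations are hyperfinite \cite{djk}.

\begin{proposition}
\label{successorproposition}
From a selector $s$ for an equivalence relation $H\subseteq E$, one can define an equivalence relation $H'$ with $H\subseteq H'\subseteq E$ and a selector for $H'$, in such a way that every $H$-class which is not a whole orbit is properly contained in an $H'$-class.
\end{proposition}

\begin{proof}
Let $Z$ be the set of those values of $s$ whose $H$-class is not a whole orbit. For $z\in Z$, let $f(z)=s(\gamma_kz)$, where $k$ is least such that $\gamma_kz$ is not $H$-related to $z$. Then $f\colon Z\to Z$ has no fixed points.

Color $z\in Z$ by the pair $\langle n, z(n)\rangle$, where $n$ is the first coordinate at which $z$ and $f(z)$ differ. The points $z$ and $f(z)$ always receive distinct colors. Going through the countably many colors greedily, build a maximal set $I\subseteq Z$ such that $I\cap f''I=0$.

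By maximality, for every $z\in Z$ at least one of $z, f(z), f(f(z))$ belongs to $f''I$. Let $t(z)$ be the first one which does. Every fiber of $t$ contains a point of $f''I$ and a point of $I$, so it has at least two elements. Extend $t$ by the identity to the other values of $s$. Then $t\circ s$ is a selector for the relation $H'$ of having the same value under $t\circ s$, and $H'$ is as required.
\end{proof}

\begin{proposition}
\label{limitproposition}
Let $\langle H_n\colon n\in\gw\rangle$ be an increasing sequence of subequivalence relations of $E$, with selectors $\langle s_n\colon n\in\gw\rangle$. From these data and a Vitali set, one can define a selector for $\bigcup_nH_n$.
\end{proposition}

\begin{proof}
For $x\in X$, let $c_x(n)$ be the least $k$ such that $\gamma_ks_n(x)=s_{n+1}(x)$. Fix an injection $\pi\colon\gw^2\to\gw$, and let
\[\rho(x)=\sum_n4^{-\pi(n, c_x(n))}.\]
The real $\rho(x)$ determines the sequence $c_x$.

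Let $C$ be a class of $\bigcup_nH_n$. For $x, y\in C$, the sequences $c_x$ and $c_y$ are eventually equal, so $\rho''C$ is contained in a single coset of $\Q$. Let $r$ be the first element of $\rho''C$ in the Vitali order.

Suppose that $x, y\in C$ and $\rho(x)=\rho(y)=r$. Choose $n$ such that $s_n(x)=s_n(y)$. Since $c_x=c_y$, one and the same group element carries $s_0(x)$ to $s_n(x)$ and $s_0(y)$ to $s_n(y)$. Hence $s_0(x)=s_0(y)$. Select this common value from $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{laddertheorem}]
By recursion on $\alpha\in\gw_1$, define increasing relations $H_\alpha\subseteq E$ with selectors $s_\alpha$. Start with equality, and use Proposition~\ref{successorproposition} at successor stages. At a limit stage take the union, and apply Proposition~\ref{limitproposition} along the ladder.

For every $x\in X$, the $H_\alpha$-class of $x$ is eventually its whole orbit. Otherwise, the map sending $\alpha$ to the least $k$ such that $\gamma_kx$ joins the class of $x$ at stage $\alpha+1$ would inject $\gw_1$ into $\gw$. For each orbit, select the value of $s_\alpha$ at the first stage $\alpha$ at which the orbit is a single class.
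\end{proof}

\begin{corollary}
\textnormal{(ZF+DC)} If there is a Vitali set and some countable Borel equivalence relation has no transversal, then $\gw_1$ is inaccessible in $L$.
\end{corollary}

\begin{proof}
By DC, $\gw_1$ is regular. If it is not inaccessible in $L$, then it is the $L$-successor of a countable ordinal. In that case $\gw_1=\gw_1^{L[x]}$ for some real $x$, and $L[x]$ contains a ladder system. By the Feldman--Moore theorem \cite{fm}, every countable Borel equivalence relation is induced by an action of a countable group. Now apply Theorem~\ref{laddertheorem}.
\end{proof}

\section{Random balance}
\label{randomsection}

Theorem~\ref{maintheorem} uses a choice of a point from each coset of $\Q$. This section shows that merely giving distinct names to the cosets is not enough.

\subsection{Definition}

Let $\kappa$ be inaccessible in $V$, and let $W=V(\R)$ be the symmetric Solovay model derived from $\kappa$. An \emph{intermediate model} is a generic extension of $V$, inside $W$, by a poset of size $<\kappa$. I use the following standard facts \cite{solovay, geometric}.

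\begin{fact}
\label{solovayfact}
\begin{enumerate}
\item $W$ satisfies ZF+DC and ``every set of reals is Lebesgue measurable''. Every element of $W$ is definable in $W$ from parameters in some intermediate model.
\item If $M$ is intermediate and $z\in W$ is a real, then $M[z]$ is intermediate and has only countably many reals in $W$.
\item If $M$ is intermediate, then $W$ is a symmetric Solovay model over $M$. In particular, the truth in $W$ of a formula with parameters in $M$ is uniformly definable in $M$.
\item Every poset of size $<\kappa$ in an intermediate model $M$ has, in $W$, $M$-generic filters containing any given condition.
\end{enumerate}
\end{fact}

\begin{definition}
Let $P\in W$ be a poset definable from parameters in $V$.

\begin{enumerate}
\item A condition is \emph{decisive over} an intermediate model $M$ if it decides every statement of the $P$-forcing language whose parameters are definable in $W$ from elements of $M$;
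\item $P$ is \emph{randomly balanced} if for every $p\in P$ there is an intermediate model $N$ and a formula with parameters in $N$ which defines, in every intermediate model $M\supseteq N$, the following two objects: a probability algebra $Q_M$ of size $<\kappa$, and a $Q_M$-name for a definition in $W$ of a condition $q\leq p$ decisive over $M$.
\end{enumerate}
\end{definition}

\noindent Balanced sets of conditions are the usual source of decisive conditions \cite[Corollary 2.3]{zapletal}. The point of (2) is that $Q_M$ depends only on the model $M$, and not on any particular real generating it.

\subsection{An example}

The following poset is one of the collapse posets of \cite{geometric}.

\begin{example}
\label{collapseexample}
Let $P$ consist of pairs $p=\langle f_p, a_p\rangle$, where $f_p$ is an injection from a countable subset of $\R/\Q$ to $\R$, and $a_p\subset\R$ is a countable set containing its range. Put $q\leq p$ if $f_p\subseteq f_q$, $a_p\subseteq a_q$, and $f_q\setminus f_p$ takes no values in $a_p$. The poset $P$ is $\sigma$-closed, adds an injection of $\R/\Q$ into $\R$, and is randomly balanced.
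\end{example}

\begin{proof}
The first two assertions are immediate. The third depends on a description of decisive conditions.

\begin{claim}
\label{decisiveclaim}
Let $M$ be an intermediate model. Let $f$ be an injection from the set of cosets meeting $M$ to $\R\cap M$, such that the map $x\mapsto f(x+\Q)$ on $\R\cap M$ belongs to $M$. Then $q=\langle f, \R\cap M\rangle$ is decisive over $M$.
\end{claim}

\begin{proof}
Suppose that two extensions of $q$ decide a statement in opposite ways. Each of them is coded by a real in an extension of $M$ by a poset of size $<\kappa$. By Fact~\ref{solovayfact}(3) and (4), there are then such extensions $q_0, q_1$ coded by reals in mutually generic extensions $M_0, M_1$ of $M$. Note that $M_0\cap M_1=M$.

A coset in the domains of both $f_{q_0}$ and $f_{q_1}$ meets both $M_0$ and $M_1$. It is therefore contained in both models, hence in $M$, and both functions agree with $f$ on it. The values of $f_{q_0}\setminus f$ lie in $M_0\setminus M$, so they avoid $a_{q_1}\subset M_1$. The same holds with the indices exchanged. Thus the coordinatewise union of $q_0$ and $q_1$ is a common lower bound, a contradiction.
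\end{proof}

\noindent Let $p\in P$, let $N$ contain a real coding $p$, and let $M\supseteq N$ be intermediate. Working in $M$, define an increasing sequence of probability algebras $Q_\alpha$ for $\alpha\leq\gw_1^M$, along with names for labels of cosets. Initially the algebra is trivial and the labels are given by $f_p$.

The algebra $Q_{\alpha+1}$ is $Q_\alpha$ followed by a product of copies of Lebesgue measure on $[0, 1]$. The product has one coordinate for each coset which meets the $Q_\alpha$-extension and has no label yet. The generic value at that coordinate is the label of the coset. The measure on $Q_{\alpha+1}$ is the iterated integral. At limit stages, take the metric completion of the union of the earlier algebras. Let $Q_M$ be the final algebra. Its definition in $M$ uses only the code for $p$.

Let $G\subset Q_M$ be generic over $M$. The algebra is c.c.c., and each of its elements belongs to some $Q_\alpha$ with $\alpha<\gw_1^M$. So every real of $M[G]$ appears at a countable stage, and its coset has a label by the next stage. The labels added at any one stage are pairwise distinct and do not belong to the model reached before that stage. Hence the labeling $f$ is injective, and $\langle f, \R\cap M[G]\rangle\leq p$. By Claim~\ref{decisiveclaim}, this condition is decisive over $M[G]$, and so over $M$.
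\end{proof}

\subsection{Consistency results}

\begin{theorem}
\label{preservationtheorem}
Let $P$ be a $\sigma$-closed randomly balanced poset. In the $P$-extension of $W$, any two Borel subsets of $\R^d$ which are equidecomposable by isometries have the same Lebesgue measure.
\end{theorem}

\begin{proof}
The poset adds no reals. So it is enough to consider Borel sets $D_0, D_1$ and isometries $\gamma_i$ for $i\in k$ in $W$, names $\dot A_i$ for $i\in k$, and a condition $p$ forcing that the sets $\dot A_i$ partition $D_0$ and the sets $\gamma_i\dot A_i$ partition $D_1$. Let $N$ witness random balance for $p$. Enlarging $N$, assume that it contains codes for the isometries and parameters defining all the other objects just listed.

Let $z\in\R^d$ and $M=N[z]$. Let $e_i(z)\in Q_M$ be the Boolean value of the statement that, in $W$, the decisive condition added by $Q_M$ forces $\check z\in\dot A_i$. This is well defined by Fact~\ref{solovayfact}(3). Let $m_i(z)$ be the measure of $e_i(z)$. The functions $m_i\colon\R^d\to[0, 1]$ belong to $W$, so they are Lebesgue measurable.

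The decisive condition is stronger than $p$ and decides each statement $\check z\in\dot A_i$. By Fact~\ref{solovayfact}(4), the elements $e_i(z)$ for $i\in k$ therefore form a partition of unity if $z\in D_0$, and they all vanish otherwise. Hence
\[\sum_{i\in k}m_i(z)=1_{D_0}(z).\]

Now $N[\gamma_i^{-1}z]=N[z]$ for each $i\in k$. So the elements $e_i(\gamma_i^{-1}z)$ all belong to the same algebra $Q_M$, and they refer to the same name for a decisive condition. The same reasoning, applied to the partition of $D_1$, gives
\[\sum_{i\in k}m_i(\gamma_i^{-1}z)=1_{D_1}(z).\]
Integrating the two identities shows that $D_0$ and $D_1$ have the same measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{consistencytheorem}]
Force over $W$ with the poset of Example~\ref{collapseexample}. Since it is $\sigma$-closed, it preserves DC and adds no reals. It adds an injection of $\R/\Q$ into $\R$, and Theorem~\ref{preservationtheorem} applies to the extension.
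\end{proof}

\end{document}
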